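\documentclass[a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Ad}{\mathbb A_{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
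\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fl}{\mathfrak l}

\begin{document}

\title[Sufficiency of the Brauer--Manin obstruction]{Sufficiency of the Brauer--Manin obstruction on log K3 surfaces with a hyperbolic node}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Brauer--Manin obstruction is the only obstruction to the integral Hasse principle and to strong approximation for a class of log K3 surfaces with nodal boundary. On a quintic del Pezzo surface it follows that, for almost all nodal anticanonical curves with real branches, the known obstruction of order $5$ is the only one.
\end{abstract}

\maketitle

\section*{Introduction}

The aim of this paper is to prove that integral points exist on log K3 surfaces whenever the Brauer group allows it. Many obstructions on such surfaces have been computed. Lyczak \cite{Ly} found one of order $5$ on the complement of an anticanonical curve in a quintic del Pezzo surface, and did so in the hope of contributing to a general conjecture. The natural candidate, raised as a question for cubic surfaces by Colliot-Th\'el\`ene and Wittenberg \cite[Questions~5.8]{CTW}, is the density of the rational points in the Brauer--Manin set. It is the integral counterpart of Skorobogatov's conjecture for K3 surfaces.

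We prove this density for a class of log K3 surfaces of arbitrarily large Picard rank. The class includes surfaces whose compactification has Picard rank one over $\Q$, among them members of Lyczak's families.

\subsection*{Main results}

Let $X$ be a smooth projective rational surface over $\Q$. Its \textit{splitting field} is the field cut out by the Galois action on $\Pic\bar X$. We call a geometrically integral anticanonical curve $C\subseteq X$ \textit{hyperbolic} if it has a node whose two branches are defined over a real quadratic field $K_C$ and are conjugate. In the cases considered below, the complement $U=X\backslash C$ is a log K3 surface.

We write $U(\Ad)_\bullet$ for the space of adelic points, with $U(\R)$ replaced by its set of connected components. We say that $U$ satisfies \textit{strong approximation with Brauer--Manin obstruction} if $U(\Q)$ is dense in $U(\Ad)_\bullet^{\Br}$. If so, every model $\cU/\Z$ whose integral Brauer--Manin set \cite{CTX} is non-empty has a Zariski dense set of integral points.

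\begin{thm}\label{thm:main}
Let $X$ be a smooth projective $\Q$-rational surface with $K_X^2\le 5$ and splitting field $L$. Assume that $X$ has a birational morphism onto a quintic del Pezzo surface, or that it has a minimal model other than $\mathbb P^2$.
\begin{enumerate}
\item There is a finite set $\mathcal E$ of real quadratic fields, depending only on $L$, such that $X\backslash C$ satisfies strong approximation with Brauer--Manin obstruction for every hyperbolic curve $C$ with $K_C\notin\mathcal E$.
\item Under the Riemann hypothesis for Dedekind zeta functions, one can take for $\mathcal E$ the set of real quadratic fields unramified outside $6\disc L$.
\end{enumerate}
\end{thm}

The first statement is unconditional, and so are the next two theorems. A proof of the hypothesis in the second statement has recently been reported, see \cite{SF} and its references; we do not rely on it.

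Every quintic del Pezzo surface $X\subseteq\mathbb P^5_\Q$ satisfies the assumptions. If $o\in X(\Q)$ lies on no line of $\bar X$, the integral linear forms $h$ for which $X\cap\{h=0\}$ is singular at $o$ form a lattice of rank $3$. Let $\mathcal H_o$ be the set of its primitive elements whose tangent cone at $o$ consists of two distinct real lines, ordered by height.

\begin{thm}\label{thm:dp5}
Let $X$ be a quintic del Pezzo surface over $\Q$ and let $o$ be as above. For $100\%$ of $h\in\mathcal H_o$ the following holds for $U_h=X\backslash\{h=0\}$.
\begin{enumerate}
\item If the splitting field of $X$ is not cyclic of degree $5$, then $U_h(\Q)$ is dense in $U_h(\Ad)_\bullet$. In particular, every model of $U_h$ satisfies the integral Hasse principle.
\item If it is cyclic of degree $5$, then $U_h(\Q)$ is dense in $U_h(\Ad)_\bullet^{\cA}$, where $\cA$ is the algebraic class of order $5$.
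\end{enumerate}
\end{thm}

Together with the local computations of \cite{Ly}, this decides the solubility of explicit equations.

\begin{thm}\label{thm:explicit}
Let $\mathcal X\subseteq\mathbb P^5_\Z$ be the model, given in \cite[Section~3]{Ly}, of the quintic del Pezzo surface with splitting field $\Q(\zeta_{11})^+$. Put $\cU_h=\mathcal X\backslash\{h=0\}$.
\begin{enumerate}
\item For every $o\in\mathcal X(\Q)$ and $100\%$ of $h\in\mathcal H_o$, the set $\cU_h(\Z)$ is non-empty if and only if $\cU_h$ is everywhere locally soluble and has no obstruction of order $5$. This condition depends only on $h$ modulo $22$.
\item For $100\%$ of the primitive forms $h=a_3u_3+a_4u_4+a_5u_5$ with $a_4^2>4a_3a_5$, the set $\cU_h(\Z)$ is Zariski dense.
\end{enumerate}
\end{thm}

Our method needs the node. For smooth anticanonical curves the question remains open, and we also say nothing about nodes with rational or non-real branches.

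\subsection*{Integral points on log K3 surfaces}

Some hypothesis on the boundary is necessary. The Brauer--Manin obstruction does not explain all failures of the integral Hasse principle on the surfaces of Harpaz \cite{Hz17}, nor on Markoff surfaces \cite{GS,LM,CTWX}, whose boundary is a triangle of rational lines.

The positive results in the literature are of three kinds. Harpaz \cite{Hz19} adapted the descent-fibration method to give sufficient conditions for the existence of $S$-integral points on certain conic log K3 surfaces with rational singular fibres. Ghosh and Sarnak \cite{GS} proved the Hasse principle for almost all Markoff surfaces. Finally, there are results on Zariski density and the Hilbert property, usually after an extension of the ground ring, see for example \cite{HT,Coc}. None of these determines the closure of the integral points, and we know of no published example of a log K3 surface with integral points for which density in the Brauer--Manin set has been proved. Wei \cite{Wei} has recently obtained such statements for Campana points, where the boundary carries finite weights.

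\subsection*{Units and pairs of primes}

A hyperbolic node produces a pencil of hyperbolas $\Nm_{K/\Q}(\xi)=f(y)$ on an open subset of $U$, in which the field $K=K_C$ does not depend on $y$. A point of a fibre is integral on $U$ if $\xi$ lies in prescribed residue classes modulo the primes occurring in $y$. One can reach these classes if a unit of $K$ has large order modulo those primes. This idea is due to Harpaz \cite[Proposition~4.1.3]{Hz17}, who combined it with a theorem of Narkiewicz \cite{Nar} to construct a log K3 surface with Zariski dense integral points.

We take $y$ to be a fixed multiple of $pq$ or of $p/q$, with $p$ and $q$ prime. These primes must lie in given Chebotarev classes, the unit must have large order modulo $pq$, and $f(y)$ must be a norm. For the last condition we use the half-dimensional sieve and a switching argument, after Iwaniec \cite{Iw}. With two primes the problem is bilinear, so that the large sieve supplies the required level of distribution. For the orders we use the argument of Gupta and Murty \cite{GM}, see also \cite{HB,Nar,Coh}. It succeeds for one among several independent units, which is why we treat many surfaces at once and why a finite set of fields is excluded. The Brauer group enters through Harari's form of the fibration method \cite{Ha94}.

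\subsection*{Outline}

Section~\ref{sec:prelim} recalls the tools. In Section~\ref{sec:pencils} we construct the pencil of hyperbolas and the Brauer classes attached to it. Section~\ref{sec:primes} contains the sieve argument and is independent of the geometry. Theorem~\ref{thm:main} is proved in Section~\ref{sec:sa}, and the applications to quintic del Pezzo surfaces in Section~\ref{sec:dp5}.

\subsection*{Notation and conventions}

The letters $\ell$, $p$ and $q$ denote primes, and $G_k$ is the absolute Galois group of $k$. Outside Section~\ref{sec:primes}, characters are continuous of finite order with values in $\Q/\Z$, and $[a/\ell]\in\frac12\Z/\Z$ is the quadratic residue symbol written additively. We identify Dirichlet characters with elements of $\H^1(\Q,\Q/\Z)$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Brauer groups}

Let $U$ be a smooth geometrically integral variety over $\Q$ with a model $\cU$. Let $Z\subseteq U$ be a smooth irreducible divisor with field of constants $k_Z$, and let $\cA\in\Br(U\backslash Z)$ have constant residue $r\in\H^1(k_Z,\Q/\Z)$. For almost all $\ell$, if $x\in\cU(\Z_\ell)$ meets $Z$ transversally above a degree one prime $\fl$ of $k_Z$, then
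\begin{equation}\label{eq:residue}
\inv_\ell\cA(x)=r(\Frob_\fl),
\end{equation}
see \cite[Corollaire~2.4.3]{Ha94}. We normalise the sign of residues by this formula. We also need the integral form of the formal lemma.

\begin{lem}[Harari]\label{lem:formal}
Let $U^\circ\subseteq U$ be a dense open subset and $\cB\subseteq\Br U^\circ$ a finite subgroup. Let $\prod_v\Omega_v$ be an open subset of $U(\Ad)$ which meets $U(\Ad)^{\Br}$, with $\Omega_\ell=\cU(\Z_\ell)$ for almost all $\ell$. For every sufficiently large finite set of places $S$ there are points $x_v\in\Omega_v\cap U^\circ(\Q_v)$ with $\sum_{v\in S}\inv_v\cA(x_v)=0$ for all $\cA\in\cB$.
\end{lem}

\begin{proof}
Consider the characters of $\cB$ that arise by evaluation at a point of $\cU(\Z_\ell)\cap U^\circ(\Q_\ell)$ for infinitely many $\ell$. The annihilator of the group they generate lies in $\Br U$, by \cite[Th\'eor\`eme~2.1.1]{Ha94}; see also \cite[Section~13.4]{CTS}. Take a Brauer--Manin point of $\prod\Omega_v$ and move its components into $U^\circ$. The sum of their evaluations over a large finite set of places kills $\cB\cap\Br U$. It can therefore be cancelled at finitely many further primes. At the remaining primes of $S$ use integral points of $U^\circ$.
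\end{proof}

\subsection{The norm one torus}

Let $K$ be a real quadratic field and $T$ the torus $\Nm(t)=1$. By Hasse's norm theorem, torsors under $T$ satisfy the Hasse principle. Hence global duality \cite[Th\'eor\`eme~2]{Ha08} shows that each character $\omega$ of $T(\Ad)/T(\Q)$ equals $t\mapsto\sum_v\inv_vb_\omega(t_v)$ for a unique $b_\omega\in\H^2(\Q,\widehat T)\subseteq\Br T$. Through the surjection $z\mapsto z/\bar z$ we may also view $\omega$ as an id\`ele class character of $K$.

For $a\in\Q^\times$ the quaternion algebra $(a,2+\Tr t)$ lies in $\Br T$. It defines the character
\[
\psi_a(z/\bar z)=\sum_v\inv_v(a,\Nm z_v).
\]
For $\ell$ odd and unramified in $K$, let $T_1(\Z_\ell)$ be the kernel of $T(\Z_\ell)\to T(\F_\ell)$. On $T(\Z_\ell)$ the character $\psi_a$ is trivial if $v_\ell(a)$ is even, and is the quadratic character of $T(\F_\ell)$ otherwise. If $\ell$ is inert, then $T(\F_\ell)$ is cyclic of order $\ell+1$.

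\subsection{Sieves}

We use the multiplicative large sieve \cite[Theorem~7.13]{IK} and the following three results. Sieve weights $\lambda^\pm_k$ of level $D$, for primes below $z\le D$, are bounded by $1$ and supported on $k\le D$. For a density function $g$ we put $\Lambda^\pm=\sum_k\lambda_k^\pm g(k)$ and $W=\prod_{\ell<z}(1-g(\ell))$.

\begin{enumerate}
\item[(FL)] \textit{The fundamental lemma} \cite[Lemma~6.3]{IK}. There are weights such that
\[
\Lambda^\pm=\big(1+O(e^{-\log D/\log z})\big)W,
\]
with an absolute constant, for all $g$ satisfying $g(\ell)\le\min(1/2,6/\ell)$.
\item[(HD)] \textit{The half-dimensional sieve} \cite[Theorem~11.12 and Chapter~14]{FI}. Assume that
\[
\prod_{w\le\ell<w'}(1-g(\ell))^{-1}\le\Big(\frac{\log w'}{\log w}\Big)^{1/2}\Big(1+\frac{c}{\log w}\Big)\qquad(2\le w<w').
\]
Fix $\log D/\log z=1+\eta$ with $0<\eta\le1$. For $z$ large in terms of $c$ and $\eta$ there are weights with $\Lambda^-\gg\sqrt\eta\,W$ and $\Lambda^+\ll W$, with absolute constants.
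\item[(MM)] \textit{The theorem of Murty and Murty} \cite{MM}. For every $n$ there is a $\kappa>0$ with the following property. Let $L'/\Q$ be Galois and let $\sigma$ lie in an abelian subgroup of $\Gal(L'/\Q)$ of index at most $n$. Let $\cP$ be the set of primes in $(B,2B]$ whose Frobenius class contains $\sigma$. Put
\[
\Delta(k)=\max_{(c,k)=1}\Big|\#\{p\in\cP\colon p\equiv c\bmod k\}-\frac{\#\cP}{\varphi(k)}\Big|.
\]
Then $\sum\Delta(k)\ll_{L',A}B(\log B)^{-A}$ for all $A$, where the sum is over the $k\le B^\kappa$ prime to $\disc L'$.
\end{enumerate}
By Cauchy--Schwarz, (MM) remains true with a fixed power of the divisor function as a weight.

\section{Pencils of hyperbolas}\label{sec:pencils}

Let $K$ be a real quadratic field. Let $f\in\Q[y]$ have degree $1$ or $2$, be irreducible over $K$, and satisfy $f(0)\ne0$. Consider the smooth surface
\[
U^\circ\colon\quad\Nm(\xi)=f(y),\qquad y\ne0,
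\]
where $\xi$ is a variable in $K$. The torus $T$ acts on $\xi$ by multiplication.

Choose a closed point of the conic $y=0$ in the surface $\Nm(\xi)=f(y)$, with residue field $L_0$. Blow it up and delete the strict transform of the conic. This adds to $U^\circ$ a divisor $Z_0\cong\mathbb A^1_{L_0}$, along which $y$ is a uniformiser.

If $\deg f=2$, put $s=-1$ and repeat the construction in the coordinates $(\xi/y,1/y)$ to add a second divisor $Z_1\cong\mathbb A^1_{L_1}$. If $\deg f=1$, put $s=1$, $Z_1=Z_0$ and $L_1=L_0$. In both cases $y^s$ is a uniformiser along $Z_1$.

\begin{dfn}
Let $L$ be a Galois number field. A smooth surface over $\Q$ is \textit{of type $(K,L)$} if it has a dense open subset of the form $U^\circ\cup Z_0\cup Z_1$ with $L_0,L_1\subseteq L$.
\end{dfn}

\begin{prop}\label{prop:geometry}
Let $X$ and $L$ be as in Theorem~\ref{thm:main} and let $C$ be a hyperbolic curve with $K_C\not\subseteq L$. Then $X\backslash C$ is of type $(K_C,L)$.
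\end{prop}

\begin{proof}
A minimal $\Q$-rational surface is $\mathbb P^2$, a smooth quadric, a Hirzebruch surface $\mathbf F_n$ with $n\ge2$, or a del Pezzo surface of degree $5$ or $6$ \cite{Isk}. The image of $C$ under a birational morphism is an integral anticanonical curve, which rules out $n>2$. So there is a birational morphism $X\to X_0$, where $X_0$ is a quintic del Pezzo surface, a minimal sextic del Pezzo surface, a smooth quadric or $\mathbf F_2$.

Since $C$ is integral and anticanonical, each blow-up in a factorisation of $X\to X_0$ is centred at a smooth point of the image of $C$. Thus the image $C_0\subseteq X_0$ is hyperbolic, with the same field $K=K_C$. If $X_0$ is not quintic, then $X\ne X_0$. In that case $X$ dominates the blow-up $X_1$ of $X_0$ in a closed point $P$ of the smooth locus of $C_0$, and the complement in $X_1$ of the strict transform of $C_0$ is open in $X\backslash C$.

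Blow up the node of $C_0$, and let $D$ be the exceptional curve and $C'$ the strict transform. Then $C'+D$ is anticanonical, $C'^2=K_{X_0}^2-4$, and $C'$ meets $D$ in two points conjugate over $K$. The node lies on no $-1$-curve, since such a curve meets $C_0$ only once. So the blow-up is a del Pezzo surface if $X_0$ is. Any $-1$-curve other than $D$ which meets $D$ is disjoint from $C'$.

Suppose that $X_0$ is quintic. Five disjoint $-1$-curves meet $D$, namely the strict transforms of the conics through the node. Contracting them gives $\mathbb P^2$, in which $C'$ is a line and $D$ a conic. In suitable coordinates on $\mathbb P^2\backslash C'$ the conic is $\Nm(\xi)=\delta$ with $\delta\ne0$. Take $f=y+\delta$, and let $Z_0$ come from one Galois orbit of contracted curves.

Suppose that $X_0$ is a quadric or $\mathbf F_2$. Contract the two rulings through the node, respectively the fibre through the node followed by the negative section. We obtain $\mathbb P^2$, in which $D$ is a line and $C'$ a conic. Again $f$ is linear, and $Z_0$ comes from $P$.

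Suppose that $X_0$ is a minimal sextic surface. Contract the three $-1$-curves which meet $D$. The result has degree $8$ and $C'^2=D^2=2$, so it is a quadric on which $C'$ and $D$ are smooth plane sections. Take these planes to be $y=\infty$ and $y=0$. Completing squares gives an equation $\Nm(\xi)=f(y)$, with $f$ separable of degree $2$ and $f(0)\ne0$. The two rulings correspond to the two contractions of $\bar X_0$ to a plane. They are conjugate because $X_0$ is minimal, so the discriminant of the quadric defines a quadratic subfield of $L$. Up to squares this discriminant is $\disc K\cdot\disc f$. Since $K\not\subseteq L$, it follows that $f$ is irreducible over $K$. The contracted curves give $Z_0$, and $P$ gives $Z_1$.

In each case the geometric components of $Z_i$ correspond to distinct classes in $\Pic\bar X$. Hence $L_i\subseteq L$.
\end{proof}

\subsection{Brauer classes on the pencil}

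Let $\theta$ be a root of $f$ and put $F=\Q(\theta)$ and $E=FK$. The symbol $\fL$ will denote a prime of $E$ above a prime $\ell$ which splits completely in $E$. It determines an identification $K\otimes\Q_\ell=\Q_\ell^2$, and we put $t_\fL=(\ell,\ell^{-1})\in T(\Q_\ell)$. Note that $\psi_a(t_\fL)=[a/\ell]$ if $\ell$ is odd and $a$ is a unit at $\ell$.

\begin{dfn}
Let $\omega$ be a character of $T(\Ad)/T(\Q)$ and let $i\in\Z/2\Z$. The pair $(\omega,i)$ is \textit{special} if $\omega(t_\fL)=i[\theta/\fL]$ for almost all $\fL$.
\end{dfn}

By Chebotarev's theorem, $(\omega,0)$ is special only if $\omega$, as a character of $G_K$, is trivial on $G_E$. So the special pairs form a group of order dividing $4$.

\begin{lem}\label{lem:classes}
For every special pair $(\omega,i)$ there is a class $\cA\in\Br U^\circ$ with the following properties.
\begin{enumerate}
\item Let $y\in\Q^\times$, let $x$ be a rational point of the fibre $U^\circ_y$, and let $t\in T(\Ad)$. Then
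\[
\sum_v\inv_v\cA(t_vx)=\omega(t)+i\psi_y(t).
\]
\item For $k=0,1$ the residue $r_k(\cA)$ along $Z_k$ lies in $\H^1(L_k,\Q/\Z)$, and $4r_k(\cA)$ is the restriction of a Dirichlet character.
\end{enumerate}
\end{lem}

\begin{proof}
Put $b=b_\omega+i(y,2+\Tr t)\in\Br(T\times\mathbb G_m)$. It vanishes at $t=1$ and is killed by $4$. Let $V$ be the generic fibre of $y$, a torsor under $T$ over $\Q(y)$. The group of geometric units of $V$ modulo constants is $\widehat T$. Moreover $\H^3(\Q(y),\mathbb G_m)=0$, see \cite[proof of Th\'eor\`eme~3.5.1]{Ha94}. Hence $b\in\H^2(\Q(y),\widehat T)$ lifts to a class $\cA\in\Br V$, and $4\cA$ comes from $\Br\Q(y)$. A unit on $V$ transforms under $T$ by the associated character. Therefore
\begin{equation}\label{eq:equivariance}
\cA(tx)=\cA(x)+b(t,y)\quad\text{in }\Br(T\times V).
\end{equation}

Consider the fibre of $U^\circ$ above a closed point $m$ of $\mathbb G_m$. It is integral, and its smooth locus is a torsor under $T$ over its field of constants. That field is $\Q(m)$ if $f(m)\ne0$, and $E$ if $f(m)=0$. Since $b$ is unramified, \eqref{eq:equivariance} shows that the residue $r$ of $\cA$ along the fibre has the same pullback under the action as under the projection. Restricting to a geometric orbit, we see that $r$ is geometrically trivial. So it comes from the field of constants.

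We claim that $r\in\H^1(E,\Q/\Z)$ comes from $F$ when $f(m)=0$. For a large prime $\fL$ choose $y\in\Z_\ell$ with $v_\fL(y-\theta)=1$. The points $\xi=(1,f(y))$ and $\xi=(f(y),1)$ meet the two geometric components of the fibre transversally. By \eqref{eq:residue} their invariants are the values of $r$ at the Frobenius elements of $\fL$ and of its conjugate over $F$. The two points differ by an element of $t_\fL T(\Z_\ell)$. By \eqref{eq:equivariance} the invariants thus differ by $\omega(t_\fL)+i[\theta/\fL]=0$. Chebotarev's theorem shows that $r$ is invariant under the cyclic group $\Gal(E/F)$, which proves the claim.

All residues of $\cA$ on $U^\circ$ now come from the base. By Faddeev's exact sequence we can cancel them with an element of $\Br\Q(y)$, and by purity the new class lies in $\Br U^\circ$. Relation \eqref{eq:equivariance} extends to $T\times U^\circ$, and (1) follows from global reciprocity.

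Since $Z_k$ is an affine line, the residue along it is constant. Since $4\cA$ comes from $\Br\Q(y)$, the character $4r_k(\cA)$ is the restriction of a residue at $y=0$ or $y=\infty$.
\end{proof}

\section{Pairs of primes}\label{sec:primes}

Fix a positive integer $n$. Let $Q$ be divisible by $4$ and by all primes up to $13$. Let $a$ and $b$ be prime to $Q$ with $\gcd(a+1,Q)=\gcd(b+1,Q)=2$.

\begin{dfn}\label{dfn:problem}
A \textit{sieve problem} for $(n,Q,a,b)$ consists of the following data.
\begin{enumerate}
\item A real quadratic field $K\subseteq\Q(\zeta_Q)$ on which $a$ and $b$ act non-trivially, and a unit $\varepsilon$ of $K$ of norm $1$ and infinite order. In this section, an \textit{inert} or \textit{split} prime is one that is so in $K$ and does not divide $Q$.
\item A Galois number field $L'\supseteq\Q(\zeta_Q)$, unramified outside $Q$, with $[L':\Q(\zeta_Q)]\le n$. Also elements $\sigma$ and $\sigma'$ of an abelian subgroup of $\Gal(L'/\Q)$ of index at most $n$, which restrict to $a$ and $b$.
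\item A polynomial $M\in\Z[u,v]$. Either $M=\alpha uv+\beta$ with $\alpha\beta\ne0$ and $s=1$, or $M=\alpha u^2+\alpha'uv+\beta v^2$ is irreducible over $K$ and $s=-1$. All primes dividing $\alpha\beta$, and in the second case $\disc M$, divide $Q$.
\end{enumerate}
We impose a \textit{parity condition}: for positive integers $(u,v)\equiv(a,b)\bmod Q$ with $M(u,v)\ne0$, the number of inert prime factors of $M(u,v)$, counted with multiplicity, is even.

A \textit{solution} is a pair of distinct primes $p,q\nmid Q$, whose Frobenius classes contain $\sigma$ and $\sigma'$ respectively, such that $M(p,q)$ has no inert prime factor and $\varepsilon^2$ has order $(p+1)(q+1)/4$ modulo $pq$.
\end{dfn}

\begin{prop}\label{prop:primes}
There is an integer $R$, depending only on $n$, such that among any $R$ sieve problems for the same $(n,Q,a,b)$ with distinct fields $K$, at least one has a solution. Under the Riemann hypothesis for Dedekind zeta functions one can take $R=1$.
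\end{prop}

The proof occupies the rest of the section. Let $\kappa=\kappa(n)$ be as in (MM). We will choose $\eta\le\min(\kappa,1/20)$ small in terms of $n$, then $\delta\le1/100$ small in terms of $n$ and $\eta$, and then $R$. Finally we let $B\to\infty$.

\textit{Unless stated otherwise, implied constants depend only on $n$}, the estimates being valid for $B$ large in terms of all the data. We write $O_*$ when the constant may depend on all the data.

Let $\cP_0$ be the set of primes $\ell<B^\delta$ not dividing $Q$. Call a prime $p\in(B,2B]$ \textit{rough} if $p\equiv a$ or $b\bmod Q$ and $p+1$ has no factor in $\cP_0$. Then $(p+1)/2$ has no prime factor below $B^\delta$. Put
\[
H=\frac{B}{\varphi(Q)\log B}\prod_{\ell\in\cP_0}\Big(1-\frac1\ell\Big).
\]
Apply (FL) to the integers in a progression, sifting by the primes below $B^{1/100}$. For $k\le B^{2/3}$ prime to $Q$ and any $c$, this gives
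\begin{equation}\label{eq:upper}
\#\{p\text{ rough}\colon p\equiv c\bmod k\}\ll\frac Hk\Big(\frac k{\varphi(k)}\Big)^2.
\end{equation}

\subsection{The order of the unit}

Call a rough prime $p$ \textit{bad} for a given problem if $\varepsilon^2$ does not have order $(p+1)/2$ modulo $p$. Equivalently, $\varepsilon$ is an $\ell$-th power in $\mu_{p+1}\subseteq\F_{p^2}^\times$ for some odd prime $\ell\mid p+1$.

\begin{lem}\label{lem:bad}
For at least one of the $R$ problems the number of bad primes is $O(H/\delta^2R)$. Under the Riemann hypothesis for Dedekind zeta functions it is $o(H)$ for every problem.
\end{lem}

\begin{proof}
The $R$ units are multiplicatively independent, because $G_\Q$ acts on them by distinct characters. Put $k=\lceil2/\delta\rceil$ and suppose that $p$ is bad for more than $2k/\delta$ problems. At most $2/\delta$ odd primes divide $p+1$. Hence, modulo a prime above $p$ in the compositum, some $k$ of the units lie in a subgroup of $\mu_{p+1}$ of order at most $3B^{1-\delta}$.

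By the pigeonhole principle these units satisfy a non-trivial multiplicative relation modulo that prime, with exponents bounded by $J=(3B^{1-\delta})^{1/k}$. There are $O_*(J^k)$ possible relations. Each forces $p$ to divide a non-zero integer of size $e^{O_*(J)}$. So there are $O_*(J^{k+1})=O_*(B^{1-\delta/2})$ such primes $p$. The first statement follows from \eqref{eq:upper} by averaging over the problems.

For the second statement we follow Hooley \cite{Ho}. Let $\ell\ge B^\delta$ be a prime which makes $p$ bad. The field $K(\zeta_\ell,\varepsilon^{1/\ell})$ is Galois over $\Q$ of degree $2\ell(\ell-1)$. The Frobenius of $p$ in it is the unique involution inverting both $\zeta_\ell$ and $\varepsilon$. By the effective Chebotarev theorem \cite{LO} there are $O_*(B/\ell^2+B^{1/2}\log B)$ such $p$. The sum over $\ell\le B^{1/2}(\log B)^{-5}$ is $o(H)$.

If $\ell>B^{1/2}(\log B)^5$, then $\varepsilon$ has order at most $3B^{1/2}(\log B)^{-5}$ modulo $p$. This holds for $O_*(B(\log B)^{-10})$ primes. By \eqref{eq:upper} the remaining $\ell$ contribute $O(H\sum1/\ell)=o(H)$.
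\end{proof}

From now on we work with the problem given by this lemma. For $\ell\nmid Q$ let $\nu(\ell)\le2$ be the number of roots of $M(u,1)$ modulo $\ell$, and put $\nu(m)=\prod_{\ell\mid m}\nu(\ell)$. For $m$ prime to $Quv$, we have $m\mid M(u,v)$ exactly when $uv^s$ is one of $\nu(m)$ unit classes $\rho$ modulo $m$. We have
\[
\sum_{\ell<w,\ \ell\text{ inert}}\frac{\nu(\ell)}\ell=\frac12\log\log w+\text{constant}+O_*\Big(\frac1{\log w}\Big),
\]
where for $s=-1$ we use that $M$ is irreducible over $K$. Put
\[
V=\prod_{\ell<B,\ \ell\text{ inert}}\Big(1-\frac{\nu(\ell)}\ell\Big).
\]
Any quantity of size $O_*(B^2(\log B)^{-10})$ is $o(H^2V)$.

\subsection{The lower bound}

Let $\cP$ be the set of primes in $(B,2B]$ whose Frobenius class contains $\sigma$, so that $\#\cP\gg B/(\varphi(Q)\log B)$. Let $\cP'$ be the set of rough primes which are not bad and whose Frobenius class contains $\sigma'$. For $\delta$ small, (FL) and (MM) give $\gg H$ rough primes in this class. So $\#\cP'\gg H$ when $R$ is large.

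Put $z=B^{1-\eta}$. Let $\mathcal N$ be the set of pairs $(p,q)\in\cP\times\cP'$ for which $p$ is rough and $M(p,q)$ has no inert prime factor below $z$.

\begin{lem}\label{lem:lower}
We have $\#\mathcal N\gg\sqrt\eta\,H^2V$.
\end{lem}

\begin{proof}
For $q\in\cP'$ and $\ell\in\cP_0$, call a class $u\in\F_\ell^\times$ forbidden if $u=-1$, or if $\ell$ is inert and $M(u,q)=0$. Let $g_q(\ell)\le3/(\ell-1)$ be the proportion of forbidden classes, and extend $g_q$ multiplicatively.

Let $k\le B^{\eta/10}$ be a squarefree product of primes in $\cP_0$. Let $m\le B^{1-\eta/2}$ be a squarefree product of inert primes in $[B^\delta,z)$. Write $A(k,m)$ for the number of $(p,q)\in\cP\times\cP'$ such that $p$ is forbidden modulo every $\ell\mid k$ and $m\mid M(p,q)$. We claim that
\begin{equation}\label{eq:level}
\sum_{k,m}\Big|A(k,m)-\#\cP\,\frac{\nu(m)}{\varphi(m)}\sum_{q\in\cP'}g_q(k)\Big|=O_*\big(B^2(\log B)^{-10}\big).
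\end{equation}
Note that $m$ has at most $1/\delta$ prime factors, and that $\sum_{m\equiv0\bmod c}1/\varphi(m)=O_*(1/\varphi(c))$. For each $\rho$, the indicator of $pq^s\equiv\rho\bmod m$ is
\[
\frac1{\varphi(m)}\sum_{c\mid m}\ \sideset{}{^*}\sum_{\chi\bmod c}\chi(pq^s\rho^{-1}),
\]
where the inner sum is over primitive complex characters.

For $c\le B^{\kappa/2}$, write the inner sum as $\sum\mu(c/c')\varphi(c')$, taken over the $c'\mid c$ with $pq^s\equiv\rho\bmod c'$. For each $q$, count the primes $p$ in the resulting classes modulo $kc'\le B^\kappa$. The main terms cancel unless $c=1$, and $c=1$ gives the main term of \eqref{eq:level}. The errors total $O_*(B\sum_{k,c'}d(k)^2\Delta(kc'))$, where $d$ is the divisor function. This is acceptable by (MM).

For $c>B^{\kappa/2}$, split the pairs $(p,q)$ into at most $k^2$ classes modulo $k$. In each class the sum over $(p,q)$ is a product of two character sums. The large sieve and Cauchy--Schwarz give
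\[
\sum_{c_0<c\le2c_0}\frac1{\varphi(c)}\sideset{}{^*}\sum_{\chi\bmod c}\Big|\sum_p\chi(p)\Big|\,\Big|\sum_q\chi(q)\Big|\ll\frac{(B+c_0^2)B}{c_0}.
\]
These conductors therefore contribute $O_*\big(B^{1+3\eta/10}(B^{1-\kappa/2}+B^{1-\eta/2})\log B\big)$. As $\eta\le\kappa$, this proves \eqref{eq:level}.

Let $I_1$ be the indicator that $p$ is forbidden at no $\ell\in\cP_0$. Let $I_2$ be the indicator that $M(p,q)$ has no inert prime factor in $[B^\delta,z)$. Let $I_1^\pm$ be the bounds for $I_1$ given by (FL) at level $B^{\eta/10}$, and $I_2^\pm$ the bounds for $I_2$ given by (HD) at level $B^{1-\eta/2}$. Then
\[
I_1I_2\ge I_1^+I_2^--(I_1^+-I_1^-)I_2^+.
\]
Sum this over $\cP\times\cP'$ and apply \eqref{eq:level}. Up to the error in \eqref{eq:level}, we find that $\#\mathcal N$ is at least
\[
\big(c_1\sqrt\eta-O(e^{-\eta/10\delta})\big)\,\#\cP\sum_{q\in\cP'}\prod_{\ell\in\cP_0}(1-g_q(\ell))\prod_{\substack{B^\delta\le\ell<z\\ \ell\text{ inert}}}\Big(1-\frac{\nu(\ell)}{\ell-1}\Big),
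\]
where $c_1>0$ is absolute. For $\delta$ small this is $\gg\sqrt\eta\,H^2V$.
\end{proof}

\subsection{Removing the unwanted pairs}

If $(p+1)/2$ and $(q+1)/2$ have a common prime factor, that factor is at least $B^\delta$. This happens for $O(B^{2-\delta})$ pairs in $\mathcal N$, including those with $p=q$. We discard them.

\begin{lem}\label{lem:switch}
The number of remaining pairs for which $M(p,q)$ has an inert prime factor is $O(\eta H^2V)$.
\end{lem}

\begin{proof}
We have $M(p,q)=O_*(B^2)$. By the parity condition, the part of $|M(p,q)|$ prime to $Q$ equals $\ell_1\ell_2m$. Here $z\le\ell_1\le\ell_2$ are inert primes, $\ell_1=O_*(B)$, and $m=O_*(B^{2\eta})$ is a product of split primes.

Fix $\ell_1$ and $m$, and put $e=\ell_1m$, so that $z\le e\le B^{1+3\eta}$. The integer $e$ is prime to $pq$. Fix also one of the $\nu(e)$ possible classes $\rho$ of $pq^s$ modulo $e$. Consider the integer pairs $(u,v)\in(B,2B]^2$ with $uv\equiv\rho\bmod e$ if $s=1$, and with $u\equiv\rho v\bmod e$ if $s=-1$. For $k$ prime to $Qe$, the number of them in a given pair of classes modulo $Qk$ is
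\[
\frac{c_eB^2}{Q^2k^2e}+O_*(B^{2/3}),
\]
where $c_e=\varphi(e)/e$ if $s=1$ and $c_e=1$ if $s=-1$. For $s=1$ this follows by completion and Weil's bound for Kloosterman sums, which give an error $O_*(B^{1/100}(e^{1/2}+B/e))$. For $s=-1$ we are counting points in a translate of a dilate of the lattice $u\equiv\rho v\bmod e$. On the non-zero vectors of this lattice $M$ is a non-zero multiple of $e$. So their length is at least a constant times $e^{1/2}$, and the error is $O_*(Be^{-1/2}+1)$.

Now restrict to $(u,v)\equiv(a,b)\bmod Q$ and apply (FL), at level $B^{1/100}$, with the primes $\ell<B^{1/100}$ not dividing $Qm$. We remove the pairs with $\ell\mid uvM(u,v)$, and for $\ell\in\cP_0$ also those with $\ell\mid(u+1)(v+1)$. The density removed is $(4+\nu(\ell))/\ell+O(\ell^{-2})$ for $\ell\in\cP_0$, and $(2+\nu(\ell))/\ell+O(\ell^{-2})$ otherwise. The total remainder is $O_*(B^{0.7})$, while $B^2/e\ge B^{0.85}$. So the number of pairs that survive is
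\[
\ll\frac{H^2}{e}\Big(\frac m{\varphi(m)}\Big)^6\prod_{\ell<B,\ \ell\nmid Q}\Big(1-\frac{\nu(\ell)}\ell\Big).
\]
To sum over $\rho$, $\ell_1$ and $m$, we use $\sum\nu(\ell_1)/\ell_1\ll\eta$ and
\[
\sum_m\frac{\nu(m)}m\Big(\frac m{\varphi(m)}\Big)^6\ll\prod_{\ell<B,\ \ell\text{ split}}\Big(1+\frac{\nu(\ell)}\ell\Big).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:badpairs}
If there are $\lambda H$ bad primes, then $O(\sqrt\lambda\,H^2V)$ pairs in $\mathcal N$ have $p$ bad.
\end{lem}

\begin{proof}
Fix $p$ and sift the integers $v\in(B,2B]$ with $v\equiv b\bmod Q$ by the primes $\ell<B^{1/100}$ not dividing $Q$. Remove the class $0$, the class $-1$ if $\ell\in\cP_0$, and the roots of $M(p,v)$ if $\ell$ is inert. These classes are distinct unless $\ell\mid M(p,-1)$. By (FL) there are $O(w(p)HV)$ choices for $q$, where
\[
w(p)=\prod_{\ell\mid M(p,-1),\ \ell\nmid Q}\Big(1+\frac1\ell\Big).
\]
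We have $w(p)^2\le\sum d(k)^2/k$, the sum being over the squarefree $k\mid M(p,-1)$ prime to $Q$. The terms with $k>B^{2/3}$ total $o(1)$. For each of the other $k$, the prime $p$ lies in one of at most $d(k)$ classes modulo $k$. So \eqref{eq:upper} gives $\sum_{p\text{ rough}}w(p)^2\ll H$, and the lemma follows by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:primes}]
A pair in $\mathcal N$ which was not discarded, and is not counted in Lemma~\ref{lem:switch} or Lemma~\ref{lem:badpairs}, is a solution. The number of solutions is therefore at least
\[
\big(c_2\sqrt\eta-O(\eta)-O(\sqrt\lambda)-o(1)\big)H^2V,
\]
where $c_2>0$ depends only on $n$. By Lemma~\ref{lem:bad} we have $\lambda\ll1/\delta^2R$. So this number is positive for $\eta$ small and $R$ large. Under the Riemann hypothesis $\lambda=o(1)$ already for $R=1$.
\end{proof}

\section{Strong approximation}\label{sec:sa}

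By Proposition~\ref{prop:geometry}, Theorem~\ref{thm:main} follows from the next result. Indeed, only finitely many quadratic fields are unramified outside $6\disc L$, and they include the quadratic subfields of $L$.

\begin{thm}\label{thm:sa}
Let $L$ be a Galois number field. Consider the real quadratic fields $K$ which are ramified at some prime not dividing $6\disc L$. For all but finitely many of them, every surface of type $(K,L)$ satisfies strong approximation with Brauer--Manin obstruction. Under the Riemann hypothesis for Dedekind zeta functions this holds for all of them.
\end{thm}

\begin{proof}
Put $n=[L:\Q]\cdot4^{8[L:\Q]}$ and let $R$ be given by Proposition~\ref{prop:primes}. Suppose that there are counterexamples for $4R$ distinct fields $K$. We keep $2R$ of them which have the same $s$. Each comes with a model $\cU$ and an open set $\prod_v\Omega_v\subseteq U(\Ad)$ which meets the Brauer--Manin set but contains no rational point. Here $\Omega_\infty$ is a connected component of $U(\R)$, and $\Omega_\ell=\cU(\Z_\ell)$ for almost all $\ell$. Under the Riemann hypothesis we start instead from a single counterexample, and the argument is the same.

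The objects $S$, $N$, $\gamma$, $\sigma$, $Q$, $a$ and $b$ below are common to all the surfaces. Everything else is attached to each surface separately, and we suppress the index.

\medskip
\textit{Step 1: local points.}
Let $\cB_0\subseteq\Br U^\circ$ be generated by one class from Lemma~\ref{lem:classes} for each special pair. Let $\mathcal D$ be the group of Dirichlet characters whose restriction to $L_0$ lies in $r_0(\cB_0)$. It is finite. Let $\cB$ be the finite group generated by $\cB_0$ and the cyclic algebras $(y,\chi)$ with $\chi\in\mathcal D$.

Choose a finite set of places $S$ containing $\infty$ and the primes up to $13$. We take it so large that, for $\ell\notin S$, we have $\Omega_\ell=\cU(\Z_\ell)$; the fields $K$ and $L$ and the characters in $r_k(\cB_0)$ are unramified at $\ell$; and $f$ is $\ell$-integral with unit discriminant, leading coefficient and constant term. By spreading out, we may also assume the following for $\ell\notin S$.
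\begin{enumerate}
\item[(A)] The set $U^\circ(\Z_\ell)$ of points with $\xi$ integral and $y$ a unit lies in $\Omega_\ell$, and $\cB$ vanishes on it.
\item[(B)] Let $\fl$ be a degree one prime of $L_k$ above $\ell$. Let $v_\ell(y)=1$ if $k=0$, and $v_\ell(y)=s$ if $k=1$. Then $U^\circ_y(\Q_\ell)\cap\Omega_\ell$ contains an orbit of $T_1(\Z_\ell)$ on which each $\cA\in\cB_0$ has invariant $r_k(\cA)(\Frob_\fl)$.
\end{enumerate}
To see (B), reduce the centre of the blow-up modulo $\fl$ and lift it to the fibre by Hensel's lemma. Every such lift is integral on the blow-up, avoids the deleted conic and meets $Z_k$ transversally. Now apply \eqref{eq:residue}.

After enlarging $S$, Lemma~\ref{lem:formal} gives points $x_v=(\xi_v,y_v)\in\Omega_v\cap U^\circ(\Q_v)$ with
\begin{equation}\label{eq:orthogonal}
\sum_{v\in S}\inv_v\cA(x_v)=0\qquad(\cA\in\cB).
\end{equation}
By moving them slightly we may assume that $f(y_v)\ne0$.

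Let $N$ be a high power of the product of the primes in $S$. We may assume that it is divisible by $\disc K$, by the conductors of the characters in $\mathcal D$, and by those of the Dirichlet characters in Lemma~\ref{lem:classes}(2). For each prime $\ell\in S$ choose a small compact open subgroup $\cK_\ell\subseteq T(\Q_\ell)$ on which $2+\Tr t$ is a square. Let $\cK_\infty$ be the identity component of $T(\R)$. We can arrange the following.
\begin{enumerate}
\item[(C)] Let $y/y_\infty>0$, and $y/y_\ell\in1+N\Z_\ell$ for the primes $\ell\in S$. Then for each $v\in S$ the set $U^\circ_y(\Q_v)\cap\Omega_v$ contains an orbit of $\cK_v$ on which $\cB$ takes the same values as at $x_v$.
\end{enumerate}
At the primes this follows from the implicit function theorem. At the real place the equation is $\xi'\xi''=f(y)$, and the set where $\xi'$ and $y$ have the same signs as at $x_\infty$ is connected.

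\medskip
\textit{Step 2: a common Frobenius element.}
Let $N_0$ be the part of $N$ supported on the primes dividing $6\disc L$. The character of each $K$ is non-trivial on the group of $\gamma\in(\Z/N\Z)^\times$ with $\gamma\equiv1\bmod N_0$. So some such $\gamma$ acts non-trivially on at least half of the fields. We keep $R$ of these surfaces.

If $\gamma\equiv-1\bmod\ell$ for a prime $\ell\mid N/N_0$, multiply its $\ell$-component by $4$. This does not affect quadratic characters, and we obtain $\gcd(\gamma+1,N)=2$. Since $L(\zeta_{N_0})$ and $\Q(\zeta_{N/N_0})$ are linearly disjoint, there is a $\sigma\in G_L$ acting on $\zeta_N$ by $\gamma$.

\medskip
\textit{Step 3: two compensating primes.}
Let $Y_0$ be the $S$-unit with the sign of $y_\infty$ for which all $y_\ell/Y_0$, $\ell\in S$, are units. These units define a class $u\in(\Z/N\Z)^\times$. For $\chi\in\mathcal D$, reciprocity for $(Y_0,\chi)$ and \eqref{eq:orthogonal} for $(y,\chi)$ give $\chi(u)=0$.

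It follows that $(u,0)$ lies in the image of
\[
G_{L_0}\longrightarrow(\Z/N\Z)^\times\times\Hom(r_0(\cB_0),\Q/\Z).
\]
Indeed, a character $(\chi,r)$ of the target which kills the image has $\chi\in\mathcal D$. Let $\tau\in G_{L_0}$ be a preimage of $(u,0)$.

For $k=0,1$ consider the abelian extension of $L_k$ generated by $\zeta_N$ and the field cut out by $r_k(\cB_0)$. Choose a degree one prime of $L_k$, above a prime $\ell_k\notin S$, whose Frobenius in this extension is $\tau\sigma^{-1}$ for $k=0$ and $\sigma^{-1}$ for $k=1$. We take the $2R$ primes $\ell_k$ to be distinct and larger than $2R+3$. Put
\[
Y=Y_0\ell_0\ell_1^s.
\]
If $p$ and $q$ are positive integers congruent to $\gamma$ modulo $N$, then $y=Ypq^s$ satisfies the hypothesis of (C).

\medskip
\textit{Step 4: primes meeting the singular fibre.}
Put $\cK_\ell=T_1(\Z_\ell)$ for $\ell=\ell_0,\ell_1$, and $\cK_\ell=T(\Z_\ell)$ for the other primes outside $S$. With $\cK=\prod_v\cK_v$, the group $G=T(\Ad)/T(\Q)\cK$ is finite. Choose a unit $\varepsilon\in T(\Q)\cap\cK$ of infinite order.

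Let $\Sigma\subseteq G\times\frac12\Z/\Z$ be the set of values taken by $(t_\fL,[\theta Y/\fL])$ for infinitely many $\fL$. For each element of $\Sigma$ and each $e\in\frac12\Z/\Z$, choose $2\#G$ primes $\fL$ with that value, and give them the label $e$. We call them the \textit{auxiliary primes} of the surface. We take the primes $\ell$ below them to be distinct for all the surfaces together, outside $S$, and different from those of Step~3.

The polynomials $f(Yw)\in\Q[w]$ of two different surfaces are coprime, because their roots have different valuations at the prime $\ell_0$ of the first surface. We require that all their resultants are units at the auxiliary primes.

Let $Q$ be the product of $N$ and all the primes chosen in Steps 3 and 4. We define unit classes $a$ and $b$ modulo $Q$, different from $-1$ modulo each of the new primes, as follows.
\begin{itemize}
\item Modulo $N$, put $a=b=\gamma$.
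\item Modulo a prime of Step~3, put $b=1$ and choose $a$ so that $f(Ya)\ne0$ for all the other surfaces.
\item Modulo an auxiliary prime $\fL$ with label $e$, choose $b$ with $[b/\ell]=e$ and determine $a$ by $Yab^s\equiv\theta\bmod\fL$. At most two values of $b$ must be avoided. By the condition on resultants, $f(Yab^s)\ne0$ modulo $\ell$ for all the other surfaces.
\end{itemize}

\medskip
\textit{Step 5: the sieve problem.}
Let $M(u,v)$ be $f(Yuv)$ if $s=1$ and $v^2f(Yu/v)$ if $s=-1$, with denominators cleared by an integer supported on the primes dividing $Q$. Let $(u,v)\equiv(a,b)\bmod Q$ be positive with $M(u,v)\ne0$, and put $y=Yuv^s$. Then $f(y)$ is a local norm from $K$ at $\infty$ and at every prime dividing $Q$. This holds on $S$ by (C), at $\ell_0$ and $\ell_1$ by (B), at the auxiliary primes of the surface because they split, and at the other primes because $f(y)$ is a unit. Hilbert reciprocity now gives the parity condition.

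Let $L''$ be the abelian extension of $L$ generated by $\zeta_N$ and the fields cut out by the restrictions to $L$ of the characters in $r_0(\cB_0)$ and $r_1(\cB_0)$, together with their conjugates under $\Gal(L/\Q)$. It is Galois over $\Q$ and unramified outside $S$. These characters are generated by at most $8[L:\Q]$ elements, each of which is killed by $4$ over $L(\zeta_N)$. So $[L'':\Q(\zeta_N)]\le n$.

Put $L'=L''(\zeta_Q)$. The abelian group $\Gal(L'/L)$ contains two elements which agree with $\sigma$ on $L''$ and act on $\zeta_Q$ by $a$ and $b$ respectively.

We have defined $R$ sieve problems. By Proposition~\ref{prop:primes} one of them has a solution $(p,q)$. From now on we consider only that surface, and we put $y=Ypq^s$.

\medskip
\textit{Step 6: a point on the fibre.}
Let $\cK'$ be obtained from $\cK$ by replacing the factors at $p$ and $q$ with $T_1(\Z_p)$ and $T_1(\Z_q)$. We construct an adelic point $x'$ of $U^\circ_y$ with $\cK'x'\subseteq\prod\Omega_v$. On $S$ we use (C). At $\ell_0$ and $p$ we use (B) with $k=0$, and at $\ell_1$ and $q$ we use (B) with $k=1$.

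At any other prime $y$ is a unit, and either $f(y)$ is a unit or the prime splits in $K$. So there we can choose a point of $U^\circ(\Z_\ell)$ on the fibre. At an auxiliary prime $\fL$ of our surface we take $\xi=(1,f(y))$. Then $t_\fL x'_\ell$ also lies in $U^\circ(\Z_\ell)$, since $\ell\mid f(y)$.

For $\cA\in\cB_0$, with residues $r_k=r_k(\cA)$, properties (A), (B), (C) and \eqref{eq:orthogonal} give
\begin{equation}\label{eq:sum}
\sum_v\inv_v\cA(x'_v)=r_0(\tau\sigma^{-1})+r_0(\sigma)+r_1(\sigma^{-1})+r_1(\sigma)=0.
\end{equation}
By Hasse's theorem the fibre has a rational point $x$. Write $x'=tx$ with $t\in T(\Ad)$. We will modify $x'$ so that $t$ becomes trivial in the finite group $G'=T(\Ad)/T(\Q)\cK'$.

The unit $\varepsilon^2$ lies in $\cK_v$ for all $v$, and it generates the subgroup of squares in $T(\F_p)\times T(\F_q)$. So every character of $G'$ has order at most $2$ on $T(\Z_p)\times T(\Z_q)$. The characters $\psi_p$ and $\psi_q$ are trivial on $\cK'$. Hence every character of $G'$ has the form
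\[
\omega+i\psi_p+i'\psi_q,
\]
where $\omega$ is a character of $G$ and $i,i'\in\Z/2\Z$. In other words, $G'$ embeds in $G\times(\frac12\Z/\Z)^2$.

Let $\fL$ be an auxiliary prime with value $(g,c)\in\Sigma$ and label $e$. Since $Ypq^s\equiv\theta\bmod\fL$, the element $t_\fL$ has image $(g,c+e,e)$ under this embedding. Let $G''\subseteq G'$ be the subgroup generated by these elements. Each of them occurs $2\#G$ times, so every element of $G''$ is the product of the $t_\fL$ over some set of auxiliary primes.

Suppose that $\omega+i\psi_p+i'\psi_q$ kills $G''$. Varying $e$ shows that $i=i'$. Then $\omega(g)=ic$ for all $(g,c)\in\Sigma$, which means that $(\omega+i\psi_Y,i)$ is special. Our character equals $(\omega+i\psi_Y)+i\psi_y$. By Lemma~\ref{lem:classes}(1) and \eqref{eq:sum} it vanishes at $t$. Therefore $t\in G''$.

Multiplying $x'$ by $t_\fL$ for a suitable set of auxiliary primes, we obtain $t\in T(\Q)\cK'$, while still $\cK'x'\subseteq\prod\Omega_v$. So $\prod\Omega_v$ contains a rational point, which is a contradiction.
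\end{proof}

\section{Quintic del Pezzo surfaces}\label{sec:dp5}

Let $X$ be a quintic del Pezzo surface and let $o\in X(\Q)$ lie on no line. As in the proof of Proposition~\ref{prop:geometry}, the blow-up of $X$ at $o$ is also the blow-up of $\mathbb P^2$ in five points of a conic $D\cong\mathbb P^1$. These points define an \'etale algebra $\Lambda$ of degree $5$ and a point $\vartheta\in\mathbb P^1(\Lambda)$. The splitting field of $X$ is that of $\Lambda$.

The hyperplane sections of $X$ singular at $o$ correspond to the lines of $\mathbb P^2$. The tangent cone at $o$ is the binary quadratic form $\Phi$ cut out on $D$ by the line. Thus $h\mapsto\Phi$ is a linear isomorphism onto the space of binary quadratic forms. The section is geometrically integral and nodal if $\Phi$ is separable and $\Phi(\vartheta)\in\Lambda^\times$. It is hyperbolic if, in addition, $\disc\Phi$ is positive and not a square.

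To apply Theorem~\ref{thm:main} we need the full Brauer group. Its algebraic part was computed in \cite{Ly}.

\begin{prop}\label{prop:brauer}
Let $C$ be a hyperbolic section with node $o$ and put $U=X\backslash C$. Assume that $\Phi(\vartheta)\notin\Q^\times\Lambda^{\times2}$. Then every class in $\Br U$ is algebraic. The group $\Br U/\Br\Q$ is $\Z/5\Z$ if $\Lambda$ is a cyclic field extension of $\Q$, and is trivial otherwise.
\end{prop}

\begin{proof}
Here $U^\circ$ is the complement in $\mathbb A^2$ of the conic $\Gamma=\{y=0\}\cong\mathbb P^1\backslash\{\Phi=0\}$. A class in $\Br U^\circ$ is determined modulo $\Br\Q$ by its residue $r\in\H^1(\Gamma,\Q/\Z)$. Its residue along the exceptional curve above a point of $\Gamma$ is the value of $r$ at that point. So the class lies in $\Br U$ if and only if $r(\vartheta)=0$.

The two punctures of $\Gamma$ are real, so complex conjugation acts by $-1$ on $\H^1(\bar\Gamma,\Q/\Z)\cong\Q/\Z$. Hence $r=\chi+i[\Phi]$, where $\chi$ is a Dirichlet character, $i\in\Z/2\Z$, and $[\Phi]$ is the class of the double cover given by $\sqrt\Phi$.

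Suppose that $i=1$ and $r(\vartheta)=0$. Corestriction from $\Lambda$ shows that $5\chi$ has order at most $2$. Its restriction to $\Lambda$ is the square class of $\Phi(\vartheta)$, contrary to the assumption.

So $\Br U/\Br\Q$ consists of the classes $(y,\chi)$ with $\chi|_\Lambda=0$. The order of such a $\chi$ divides the degree of each factor of $\Lambda$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dp5}]
By Theorem~\ref{thm:main} and Proposition~\ref{prop:brauer}, the conclusion holds unless $\Phi(\vartheta)$ is not invertible, $\disc\Phi$ lies in one of finitely many square classes, or $\Phi(\vartheta)\in\Q^\times\Lambda^{\times2}$. In the last case $\Phi(\vartheta_1)\Phi(\vartheta_2)$ is a square in the splitting field, where $\vartheta_1$ and $\vartheta_2$ are two of the five points. As a polynomial in the coefficients of $\Phi$, this is a product of two independent linear forms.

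All three conditions therefore define thin subsets of $\Q^3$. These contain $o(B^3)$ lattice points of height at most $B$ \cite[Chapter~3]{Se}, whereas $\mathcal H_o$ contains $\gg B^3$ such points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
The ten lines form two Galois orbits of size $5$, and at most two lines pass through a point. So no rational point lies on a line, and Theorem~\ref{thm:dp5} applies to every $o$. By \cite[Section~4]{Ly}, the scheme $\cU_h$ is everywhere locally soluble unless $h\equiv u_2+u_5\bmod2$, and the obstruction of order $5$ depends only on $h$ modulo $11$. This proves (1).

For (2) take $o=(1:0:0:0:0:0)$. In the chart $u_0=1$, the first three equations of $\mathcal X$ give
\[
(u_3,u_4,u_5)=(w^2,wu_2,u_2^2)+\text{terms of higher order},\qquad w=u_1-11u_2.
\]
So the forms singular at $o$ are the $h=a_3u_3+a_4u_4+a_5u_5$, and the tangent cone has discriminant $a_4^2-4a_3a_5$. No such $h$ is congruent to $u_2+u_5$ modulo $2$.

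By \cite[Section~4]{Ly}, the invariant map at $11$ is surjective unless the polynomial
\[
h(1,y,z,y^2,yz,y^3+z^2)=a_3y^2+a_4yz+a_5(y^3+z^2)
\]
is constant or a separable quadratic polynomial in $y$ modulo $11$. For primitive $h$ it is neither. So there is no obstruction, and Theorem~\ref{thm:dp5} gives a Zariski dense set of integral points.
\end{proof}

\begin{thebibliography}{CTWX}

\bibitem[Coc]{Coc} S.~Coccia, \textit{The Hilbert property for integral points of affine smooth cubic surfaces}, J. Number Theory \textbf{200} (2019).

\bibitem[Coh]{Coh} J.~Cohen, \textit{Primitive roots in quadratic fields}, arXiv:math/0310205.

\bibitem[CTS]{CTS} J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, \textit{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem[CTWX]{CTWX} J.-L.~Colliot-Th\'el\`ene, D.~Wei and F.~Xu, \textit{Brauer--Manin obstruction for Markoff surfaces}, Ann. Sc. Norm. Super. Pisa \textbf{21} (2020).

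\bibitem[CTW]{CTW} J.-L.~Colliot-Th\'el\`ene and O.~Wittenberg, \textit{Groupe de Brauer et points entiers de deux familles de surfaces cubiques affines}, Amer. J. Math. \textbf{134} (2012).

\bibitem[CTX]{CTX} J.-L.~Colliot-Th\'el\`ene and F.~Xu, \textit{Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms}, Compos. Math. \textbf{145} (2009).

\bibitem[FI]{FI} J.~Friedlander and H.~Iwaniec, \textit{Opera de cribro}, Amer. Math. Soc., 2010.

\bibitem[GS]{GS} A.~Ghosh and P.~Sarnak, \textit{Integral points on Markoff type cubic surfaces}, Invent. Math. \textbf{229} (2022).

\bibitem[GM]{GM} R.~Gupta and M.~R.~Murty, \textit{A remark on Artin's conjecture}, Invent. Math. \textbf{78} (1984).

\bibitem[Ha94]{Ha94} D.~Harari, \textit{M\'ethode des fibrations et obstruction de Manin}, Duke Math. J. \textbf{75} (1994).

\bibitem[Ha08]{Ha08} D.~Harari, \textit{Le d\'efaut d'approximation forte pour les groupes alg\'ebriques commutatifs}, Algebra Number Theory \textbf{2} (2008).

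\bibitem[Hz17]{Hz17} Y.~Harpaz, \textit{Geometry and arithmetic of certain log K3 surfaces}, Ann. Inst. Fourier \textbf{67} (2017); numbering as in arXiv:1511.01285.

\bibitem[Hz19]{Hz19} Y.~Harpaz, \textit{Integral points on conic log K3 surfaces}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[HT]{HT} B.~Hassett and Yu.~Tschinkel, \textit{Density of integral points on algebraic varieties}, in: Rational points on algebraic varieties, Progr. Math. \textbf{199}, Birkh\"auser, 2001.

\bibitem[HB]{HB} D.~R.~Heath-Brown, \textit{Artin's conjecture for primitive roots}, Quart. J. Math. \textbf{37} (1986).

\bibitem[Ho]{Ho} C.~Hooley, \textit{On Artin's conjecture}, J. reine angew. Math. \textbf{225} (1967).

\bibitem[Isk]{Isk} V.~A.~Iskovskikh, \textit{Factorization of birational maps of rational surfaces from the viewpoint of Mori theory}, Russian Math. Surveys \textbf{51} (1996).

\bibitem[Iw]{Iw} H.~Iwaniec, \textit{Primes of the type $\varphi(x,y)+A$ where $\varphi$ is a quadratic form}, Acta Arith. \textbf{21} (1972).

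\bibitem[IK]{IK} H.~Iwaniec and E.~Kowalski, \textit{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[LO]{LO} J.~C.~Lagarias and A.~M.~Odlyzko, \textit{Effective versions of the Chebotarev density theorem}, in: Algebraic number fields, Academic Press, 1977.

\bibitem[LM]{LM} D.~Loughran and V.~Mitankin, \textit{Integral Hasse principle and strong approximation for Markoff surfaces}, Int. Math. Res. Not. (2021).

\bibitem[Ly]{Ly} J.~Lyczak, \textit{Order $5$ Brauer--Manin obstructions to the integral Hasse principle on log K3 surfaces}, arXiv preprint, 2020.

\bibitem[MM]{MM} M.~R.~Murty and V.~K.~Murty, \textit{A variant of the Bombieri--Vinogradov theorem}, in: Number theory (Montreal, 1985), CMS Conf. Proc. \textbf{7}, 1987.

\bibitem[Nar]{Nar} W.~Narkiewicz, \textit{Units in residue classes}, Arch. Math. \textbf{51} (1988).

\bibitem[SF]{SF} T.~Sch\"urenberg and T.~Freudenberg, \textit{Fair balancing of numbers under the doubling rule}, arXiv:2612.34504.

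\bibitem[Se]{Se} J.-P.~Serre, \textit{Topics in Galois theory}, second edition, A K Peters, 2008.

\bibitem[Wei]{Wei} D.~Wei, \textit{Campana strong approximation on generalized Markoff surfaces}, arXiv:2610.13528.

\end{thebibliography}

\end{document}
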